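# The Benjamin–Ono Hierarchy in the Long-Time Limit: Soliton Resolution and a Universal Decay Law

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each flow of order $m\ge3$ in the Benjamin–Ono hierarchy, we obtain long-time asymptotics uniformly on the real line, for smooth data of any size with $xu_0\in L^2$. Every such solution resolves into finitely many solitons and a free wave. For generic data, the solution minus its solitons equals $-2\pi m/\ln t$ times the fundamental solution of the linearized equation, up to $O(t^{-1/m}/\ln^2t)$. Its supremum therefore decays faster than the linear rate, with a constant independent of the data.

## 1. Introduction

For integrable data, the solution of $\partial_tu+\partial_x^3u=0$ equals $(\int u_0)(3t)^{-1/3}\mathrm{Ai}(x/(3t)^{1/3})+o(t^{-1/3})$, uniformly in $x$. For integrable equations with this linear part, the behavior where $x=O(t^{1/3})$ is decided by the reflection coefficient at zero energy. For the defocusing modified Korteweg–de Vries equation, the rate survives and the Airy function becomes a Painlevé transcendent depending on the data [4]. For the Korteweg–de Vries equation, generic data give a universal Painlevé profile, but it is smaller than the oscillations found elsewhere on the line [3].

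Another integrable equation with the same linear part is the third-order Benjamin–Ono equation
$$\partial_tu+\partial_x^3u+\tfrac32\partial_x(u|D|u)+\tfrac32|D|(u\partial_xu)-\partial_x(u^3)=0,\qquad D=-i\partial_x .$$
Let $\Pi$ be the projector onto the Hardy space $L^2_+$, let $T_af=\Pi(af)$, and let $L_u=D-T_u$. The Benjamin–Ono (BO) hierarchy consists of the equations
$$\partial_tu=\partial_x\nabla E_{m-1}(u),\qquad E_k(u):=\langle L_u^k\Pi u,\Pi u\rangle, \tag{1.1}$$
with linear part $\partial_tu=\partial_x|D|^{m-1}u$. The case $m=2$ is the BO equation, and $m=3$ is the equation above.

For $m=2$, Ifrim and Tataru [11] proved dispersive decay of small solutions over long times and conjectured soliton resolution. Gassot, Gérard and Miller [8] proved resolution for localized data. It was then extended to rougher data by Pan and Tian [14], and to all of $L^2$, in modified form, by Frank and Read [6]; see also [1]. For rational data satisfying a genericity condition, Gassot, Gérard and Miller [9] found a universal profile of size $t^{-1/2}/\ln t$ in the region $x=O(t^{1/2})$.

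Much less is known for $m\ge3$. Gérard and He [10] gave an explicit formula for these flows and classified their traveling waves. Gassot and Gérard [7, Remark 5.4] suggested that their analysis of radiationless solutions adapts to the hierarchy. For $m=3$, Wan [15] proved dispersive bounds for localized data of small size $\varepsilon$, up to times $t\ll\varepsilon^{-12}$. To our knowledge, neither global decay nor soliton resolution in the presence of radiation was known for any $m\ge3$. We prove both and identify the sharp decay law.

### 1.1. Results

Fix $m\ge3$. Let $\mathcal X$ be the space of real $u\in H^\infty(\mathbb R)$ with $xu\in L^2$. For $u_0\in\mathcal X$, equation (1.1) has a unique solution $u\in C(\mathbb R,H^\infty)$ (Appendix B).

We write $\hat f(\xi)=\int e^{-ix\xi}f\,dx$. Define $X^*$ on $L^2_+$ by $\widehat{X^*f}=i\hat f'$, for $\hat f\in H^1(0,\infty)$, and put $I_+(f)=\hat f(0^+)$. The operator $L_{u_0}$ has finitely many eigenvalues $\lambda_1<\dots<\lambda_n<0$, with normalized eigenfunctions $\phi_j$. Set
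$$p_j:=-\langle X^*\phi_j,\phi_j\rangle,\qquad c_j:=-m\lambda_j^{m-1},\qquad u_{\rm sol}(t,x):=\sum_{j=1}^n\frac{2\operatorname{Im}p_j}{|x-c_jt+p_j|^2}.$$
Here $\operatorname{Im}p_j=1/(2|\lambda_j|)$, and the speeds $c_j$ are distinct and nonzero.

For $\lambda>0$, let $N(x,\lambda)$ be the bounded solution of $DN-\Pi(u_0N)=\lambda N$ with $e^{-i\lambda x}N\to1$ as $x\to-\infty$. The reflection coefficient and the associated free wave are
$$b(\lambda):=\int_{\mathbb R}u_0\overline{N(x,\lambda)}\,dx,\qquad u_{\rm lin}(t,x):=\frac1\pi\operatorname{Re}\int_0^\infty b(\lambda)e^{i(x\lambda+t\lambda^m)}d\lambda .$$

We call $u_0$ *generic* if $\Pi u_0$ is not in the range of $L_{u_0}$. Put
$$\epsilon_0(\lambda):=\frac1{\ln(e+1/\lambda)},\qquad \epsilon(\lambda):=\begin{cases}\epsilon_0(\lambda),&u_0\text{ generic},\\ \min\{1,\lambda^{1/2}\},&\text{otherwise}.\end{cases}$$

**Theorem 1.1.** *For $u_0\in\mathcal X$, the function $b$ is locally absolutely continuous, and $\lambda^kb\in L^2(0,\infty)$ for all $k\ge0$. There is a nonnegative $\beta\in L^2(0,\infty)$ such that*
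$$|b|\lesssim\epsilon,\qquad |b'|\lesssim\epsilon\,\epsilon_0/\lambda+\beta .$$
*If $u_0$ is generic, then $b(\lambda)=2\pi/\ln\lambda+O(\ln^{-2}\lambda)$ as $\lambda\downarrow0$.*

The dichotomy and the logarithmic law are due to Kaup and Matsuno [12] and Wu [17], and the theorem shows that our definition of genericity agrees with theirs. We include a proof because we need the bound on $b'$. The next result justifies the word generic.

**Theorem 1.2.** *Generic data form an open subset of $\mathcal X$ for the norm $\|\langle x\rangle u\|_{L^2}$. If $u_0\ne0$, then $\mu u_0$ is generic for all real $\mu$ outside a discrete set, and for all small $\mu\ne0$.*

Our main estimate is expressed through the scales
$$\tau:=t^{-1/m},\qquad \Lambda:=\max\Big\{\tau,\Big(\frac{|x|}{mt}\Big)^{1/(m-1)}\Big\},\qquad \rho:=(t\Lambda^{m-2})^{-1/2}.$$
The quantity $\rho$ is the usual dispersive envelope. For $m=3$ it is comparable to $t^{-1/4}(|x|+t^{1/3})^{-1/4}$.

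**Theorem 1.3.** *Let $u_0\in\mathcal X$. There are $C,T$ such that, for all $t\ge T$ and $x\in\mathbb R$, we have $|u_{\rm lin}|\le C\epsilon(\Lambda)\rho$ and*
$$|u-u_{\rm sol}-u_{\rm lin}|\le C\,\epsilon(\Lambda)\rho\,\Big(\frac1{\ln t}+\sum_{j=1}^n\frac1{\langle x-c_jt\rangle}\Big). \tag{1.2}$$

Let $K(t,x):=\frac1\pi\int_0^\infty\cos(x\lambda+t\lambda^m)\,d\lambda$ be the fundamental solution of the linearized equation.

**Theorem 1.4.** *Let $u_0\in\mathcal X$. If $u_0$ is generic, then as $t\to+\infty$,*
$$\Big\|u(t)-u_{\rm sol}(t)+\frac{2\pi m}{\ln t}K(t)\Big\|_{L^\infty(\mathbb R)}=O\Big(\frac{t^{-1/m}}{\ln^2t}\Big).$$
*Otherwise, $\|u(t)-u_{\rm sol}(t)\|_{L^\infty(\mathbb R)}=O(t^{-3/(2m)})$.*

**Theorem 1.5.** *For every $u_0\in\mathcal X$ and every $s\ge0$, $\|u(t)-u_{\rm sol}(t)-u_{\rm lin}(t)\|_{H^s}\to0$ as $t\to+\infty$.*

Negative times follow from the symmetry $u(t,x)\mapsto u(-t,-x)$.

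### 1.2. Properties of the profile

Since $K(t,x)=t^{-1/m}K(1,t^{-1/m}x)$, every generic solution satisfies
$$\lim_{t\to+\infty}t^{1/m}\ln t\,\|u(t)-u_{\rm sol}(t)\|_{L^\infty}=2\pi m\|K(1,\cdot)\|_{L^\infty}.$$
For the third-order equation,
$$u(t,x)=u_{\rm sol}(t,x)-\frac{6\pi}{(3t)^{1/3}\ln t}\,\mathrm{Ai}\Big(\frac{x}{(3t)^{1/3}}\Big)+O\Big(\frac{t^{-1/3}}{\ln^2t}\Big),$$
and the limit above is $6\pi\,3^{-1/3}\max|\mathrm{Ai}|\approx7.00$. Thus the Airy rate $t^{-1/3}$ never occurs, although $\int u\,dx$ is conserved.

Setting $m=2$ in $-2\pi mK$ gives the profile of [9]. For $m=2$, however, that profile does not decay in space, and the radiation elsewhere is larger. For $m\ge3$ it governs the supremum over the whole line.

### 1.3. Further remarks

For odd $m$ the solitons travel inside the radiation zone, and (1.2) covers this overlap. For $m=3$, the nongeneric rate $t^{-1/2}$ is optimal unless $b=0$. Indeed, by Theorem 1.5, a fixed amount of $L^2$ norm then remains in an interval of length $O(t)$.

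Our data class differs from Wan's. We require smoothness but no smallness, our constants depend on $u_0$, and we do not estimate $\partial_xu$ pointwise.

The proof uses the inverse scattering equations of Fokas and Ablowitz [5]. Frank and Read [6] solve these through the resolvent of a self-adjoint operator, treating the high-energy phase of the Jost function as a parameter. Our energy estimate rests on the same symmetry. We determine that phase at each point $(t,x)$ from a zero-energy condition, in which the sign of $2\pi/\ln\lambda$ is essential. The factor $\Gamma$ used below is an analogue of the scalar conjugation of Deift and Zhou [4].

### 1.4. Outline of the paper

Section 2 treats oscillatory integrals, and Section 3 proves Theorem 1.3. Section 4 deduces Theorems 1.4 and 1.5. Appendix A proves Theorems 1.1 and 1.2, and Appendix B derives the inverse equations along the flow.

## 2. Proof of Theorem 1.3: linear estimates

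Throughout, $t$ is large, and implicit constants depend only on $u_0$ and $m$. Unless otherwise indicated, integrals and norms refer to $\lambda\in(0,\infty)$. Put
$$\epsilon_*:=\epsilon(\Lambda),\qquad \gamma:=\rho/\Lambda=(\tau/\Lambda)^{m/2}\le1,\qquad \ell:=\ln(2/\gamma),\qquad y:=\lambda/\Lambda .$$
We have $\rho=\tau(\Lambda/\tau)^{1-m/2}\le\tau$, and
$$\epsilon(\lambda)\lesssim(1+y)^{1/2}\epsilon_*,\qquad \rho\ell\lesssim\min\{1,\Lambda\}\lesssim\epsilon_*^2,\qquad \epsilon_*\gamma^{1/4}\lesssim1/\ln t. \tag{2.1}$$
For the second bound, use $\rho\ell\lesssim\Lambda\gamma^{2/3}$ and $\gamma\le\Lambda^{-3/2}$ when $\Lambda\ge1$. For the third, separate the cases $\Lambda\le\tau^{1/2}$ and $\Lambda>\tau^{1/2}$. We also use $\int_0^\delta\epsilon_0^2\,d\lambda/\lambda\lesssim1/|\ln\delta|$ for $\delta\le\frac12$.

### 2.1. A regularized integration by parts

Let $\theta(\lambda):=x\lambda+t\lambda^m$. Let $\lambda_*$ be the positive zero of $\theta'$ if $x<0$, and let $\lambda_*=0$ otherwise. Define
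$$\chi:=\mathbf 1_{\lambda>\lambda_*},\qquad \Delta:=\min\{\lambda,|\lambda-\lambda_*|\},\qquad w:=\frac1{1+\Delta|\theta'|},\qquad \omega:=\operatorname{sgn}(\theta')\,\Delta w .$$
Since $\Delta|\theta''|\le(m-1)|\theta'|$, the function $\omega$ is Lipschitz, with $|\omega'|\lesssim w$. Also $\omega\theta'=1-w$. Hence, for any locally absolutely continuous $a$,
$$ae^{i\theta}=h'+r,\qquad h:=-i\omega ae^{i\theta},\qquad r:=\big(wa+i(\omega a)'\big)e^{i\theta}, \tag{2.2}$$
and $|r|\lesssim w(|a|+\Delta|a'|)$.

The weight satisfies
$$w\lesssim\frac1{1+\Delta^2/\rho^2}\ \ (y>0),\qquad w\lesssim\frac1{1+y/\gamma^2}\ \ (y\le\tfrac12),\qquad w\lesssim\gamma^2y^{-m}\ \ (y\ge2). \tag{2.3}$$
To see this, note that $\Delta\ge\lambda/2$ and $|\theta'|\gtrsim t\lambda^{m-1}$ for $y\ge2$. For $y\le2$ the bounds are trivial if $\Lambda=\tau$. If $\Lambda>\tau$, they follow from $\theta'=mt(\lambda^{m-1}+\operatorname{sgn}(x)\Lambda^{m-1})$. In particular,
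$$\Delta w\lesssim\min\{\rho,\rho^2/\Delta\}.$$

**Lemma 2.1.** *Let $\mathfrak r:=w(\epsilon+\Delta\beta)$. Then*
$$\int\frac{\mathfrak r}{(\Delta w)^{1/2}}+\|\mathfrak r\|_2\lesssim\epsilon_*\rho^{1/2},\qquad \|\mathfrak r\|_1\lesssim\epsilon_*\rho,$$
$$\int\frac{\Delta w\epsilon^2}{\lambda}\lesssim\epsilon_*^2\rho\gamma^{1/2},\qquad \int\frac{\mathfrak r}{\lambda^{1/2}}\lesssim\epsilon_*(\rho\gamma)^{1/2}.$$

*Proof.* Integrating (2.3) over $y\le\frac12$, $\frac12\le y\le2$ and $y\ge2$ gives
$$\begin{aligned}&\int(1+y)^{1/2}(w/\Delta)^{1/2}\lesssim\rho^{1/2},&&\int(1+y)w\lesssim\rho,\\ &\int(1+y)\frac{\Delta w}\lambda\lesssim\rho\gamma\ell,&&\int(1+y)^{1/2}\frac{w}{\lambda^{1/2}}\lesssim(\rho\gamma)^{1/2}.\end{aligned} \tag{2.4}$$
In the first integral, use the first bound of (2.3) on all of $y\le2$. Convergence at infinity uses $m\ge3$. Together with (2.1), these bounds handle the terms containing $\epsilon$.

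For the terms containing $\beta$, the third integral gives $\int\Delta w\lesssim\rho^2\ell$. By Cauchy–Schwarz and $\Delta w\lesssim\rho$,
$$\int\beta(\Delta w)^{1/2}\lesssim\rho\ell^{1/2},\qquad \|\Delta w\beta\|_2\lesssim\rho,\qquad \int\frac{\Delta w\beta}{\lambda^{1/2}}\lesssim\rho(\gamma\ell)^{1/2}.$$
These suffice because $\rho\ell\lesssim\epsilon_*^2$. The bound on $\|\mathfrak r\|_1$ follows from the first estimate of the lemma and $\Delta w\lesssim\rho$. ∎

### 2.2. Oscillatory integrals

Call $a\in L^1\cap L^2$ *admissible* if $|a|\lesssim\epsilon$ and $|a'|\lesssim\epsilon/\lambda+\beta$. The function $b$ is admissible. So is its product with any $f$ satisfying $|f|+\lambda|f'|\lesssim1$.

Let
$$\mathcal CF(\lambda):=\frac1{2\pi i}\int_0^\infty\frac{F(\mu)\,d\mu}{\mu-\lambda-i0},\qquad \mathcal J:=\mathcal C-\chi .$$
The operator $\mathcal C$ is the compression to $(0,\infty)$ of the Hardy projector in $\lambda$. Thus $\mathcal J$ is self-adjoint on $L^2(0,\infty)$, with norm at most one.

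**Lemma 2.2.** *Let $a$ be admissible and $g=ae^{i\theta}$. Then*
$$\Big|\int g\Big|\lesssim\epsilon_*\rho,\qquad \|\mathcal Jg\|_2\lesssim\epsilon_*\rho^{1/2},$$
$$\Big\|\frac h\lambda\Big\|_2+\Big\|\frac1\lambda\int_0^\lambda g\Big\|_2+\Big\|\int_\lambda^\infty\frac{g(\mu)}\mu\,d\mu\Big\|_2\lesssim\epsilon_*\rho^{1/2}\gamma^{1/4}.$$

*Proof.* In (2.2) we have $|h|\lesssim\Delta w\epsilon$ and $|r|\lesssim\mathfrak r$, and $h$ vanishes at $0$, $\lambda_*$ and $\infty$. Lemma 2.1 gives the bounds on $\int g$ and on $h/\lambda$, since $\Delta w\le\lambda$. Next,
$$\int_0^\lambda g=h+\int_0^\lambda r,\qquad \int_\lambda^\infty\frac g\mu=-\frac h\lambda+\int_\lambda^\infty\frac h{\mu^2}+\int_\lambda^\infty\frac r\mu .$$
By the inequalities of Hardy and Minkowski, the two remaining norms in the last estimate are $\lesssim\|h/\lambda\|_2+\int\mathfrak r\lambda^{-1/2}$.

Finally, $\mathcal Jg=\mathcal C((1-\chi)g)-(1-\mathcal C)(\chi g)$. By Plancherel's theorem, it suffices to bound in $L^2(s>0)$ the two integrals
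$$\int_0^{\lambda_*}ae^{i(\theta-s\lambda)}d\lambda,\qquad \int_{\lambda_*}^\infty ae^{i(\theta+s\lambda)}d\lambda .$$
In each, the derivative of the phase has modulus $|\theta'|+s$. So (2.2) applies with $w_s=(1+\Delta|\theta'|+\Delta s)^{-1}$ in place of $w$, and each integral is $\lesssim\int w_s(\epsilon+\Delta\beta)$. Since $\|w_s\|_{L^2(ds)}=(w/\Delta)^{1/2}$, Minkowski's inequality and Lemma 2.1 finish the proof. ∎

In particular, $|u_{\rm lin}|\lesssim\epsilon_*\rho$.

## 3. Proof of Theorem 1.3: the nonlinear problem

### 3.1. The inverse equations

Put $b_t:=e^{it\lambda^m}b$ and $S_j:=i/(x-c_jt+p_j)$, so that $u_{\rm sol}=2\operatorname{Re}\sum S_j$. The following form of the Fokas–Ablowitz equations is proved in Appendix B.

**Proposition 3.1.** *For each $(t,x)$ there are numbers $\Phi_j=O(1)$ and bounded continuous functions $N,M$ of $\lambda>0$, with $N\in C^1$ and $N-M\to0$ as $\lambda\downarrow0$, such that*
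$$\Pi u(t,x)=\sum_j\Phi_j+\frac1{2\pi}\int b_tN, \tag{3.1}$$
$$\Phi_j=S_j\Big(1+\sum_{k\ne j}\frac{\Phi_k}{\lambda_k-\lambda_j}+\frac1{2\pi}\int\frac{b_tN}{\lambda-\lambda_j}\Big), \tag{3.2}$$
$$\partial_\lambda(e^{-i\lambda x}N)=-\frac{\overline{b_t}\,e^{-i\lambda x}}{2\pi\lambda}M,\qquad M=M_d+i\,\mathcal C(b_tN), \tag{3.3}$$
*where $M_d(\lambda):=1+\sum_j\Phi_j/(\lambda_j-\lambda)$.*

The bound on $\Phi_j$ is uniform in $(t,x)$. No uniformity is asserted yet for $N$ and $M$. Define
$$\Gamma:=\exp\Big(-\frac i{2\pi}\int_0^\lambda\chi|b|^2\frac{d\mu}\mu\Big),\qquad a:=b\Gamma,\qquad g:=ae^{i\theta},\qquad \nu:=\frac{e^{-i\lambda x}N}\Gamma .$$
Then $a$ is admissible, $b_tN=g\nu$, and (3.3) becomes
$$-\lambda\nu'=\frac{\bar g}{2\pi}Z,\qquad Z:=M-i\chi g\nu=M_d+i\mathcal J(g\nu). \tag{3.4}$$
Since $\lambda\nu'\in L^2$, the limit $\nu_\infty:=\nu(\infty)$ exists. Hardy's inequality gives $\nu-\nu_\infty\in L^2$. Let $Q_0:=1+\sup|\nu|$.

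### 3.2. The energy estimate

**Lemma 3.2.** *We have $\|\nu-\nu_\infty\|_2+\|Z-M_d\|_2\lesssim Q_0\epsilon_*\rho^{1/2}$. For $f=1$ and for $f=1/(\lambda-\lambda_j)$,*
$$\int fg\nu=\nu_\infty\int fg+O\Big(\frac{Q_0\epsilon_*\rho}{\ln t}\Big). \tag{3.5}$$

*Proof.* Let $H:=\frac1{2\pi}\int_\lambda^\infty\bar gM_d\,d\mu/\mu$. Lemma 2.2, applied to $a\overline{M_d}$, gives $\|H\|_2\lesssim\epsilon_*\rho^{1/2}$. The function $v:=\nu-\nu_\infty-H$ satisfies
$$-\lambda v'-\frac i{2\pi}\bar g\mathcal J(gv)=\frac i{2\pi}\bar g\mathcal J(\nu_\infty g+gH).$$
Pair this equation with $v$ and take real parts. The first term gives $\frac12\|v\|_2^2$, because $v,\lambda v'\in L^2$. The second gives zero, because $\bar g\mathcal Jg$ is self-adjoint. Hence
$$\|v\|_2\lesssim Q_0\|\mathcal Jg\|_2+\|H\|_2\lesssim Q_0\epsilon_*\rho^{1/2}.$$
This bounds $\nu-\nu_\infty$, and therefore also $Z-M_d=i\nu_\infty\mathcal Jg+i\mathcal J(g(\nu-\nu_\infty))$.

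Next let $F:=\int_0^\lambda fg$, so that $\|F/\lambda\|_2\lesssim\epsilon_*\rho^{1/2}\gamma^{1/4}$. Integration by parts and (3.4) give
$$\int fg\nu=\nu_\infty\int fg+\frac1{2\pi}\int\frac F\lambda\,\bar g\,(Z-M_d)+\frac1{2\pi}\int\frac F\lambda\,\bar gM_d .$$
The middle term is $O(Q_0\epsilon_*^2\rho\gamma^{1/4})$ by Cauchy–Schwarz. For the last term, write $g\overline{M_d}=h'+r$ as in (2.2). Then
$$\int\frac F\lambda\,\bar gM_d=\int\frac F\lambda\Big(\bar r+\frac{\bar h}\lambda\Big)-\int\frac{fg\bar h}\lambda=O(\epsilon_*^2\rho\gamma^{1/4})$$
by Lemmas 2.1 and 2.2. Now use the last bound in (2.1). ∎

### 3.3. The condition at zero energy

**Lemma 3.3.** *For $t$ large, uniformly in $x$, we have $Q_0\lesssim1$ and $\nu_\infty=M_d(0)+O(1/\ln t)$.*

*Proof.* Put $\delta:=\tau^{1/4}$ and
$$A(\lambda):=M_d(0)+\frac1{2\pi}\int_\lambda^\infty g\nu\,\frac{d\mu}\mu,\qquad \mathcal R:=Z-A,\qquad V:=\frac g{2\pi\lambda}.$$
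Then
$$\nu'=-\bar V(A+\mathcal R),\qquad A'=-V\nu. \tag{3.6}$$

*Step 1: the range $\lambda\ge\delta$.* By Lemmas 2.2 and 3.2 and Hardy's inequality, both $\nu-\nu_\infty$ and $A-M_d(0)$ have $L^2$ norm $O(Q_0\tau^{1/2})$. Also $\|\lambda\nu'\|_2+\|\lambda A'\|_2\lesssim Q_0$. The inequality $|f(\lambda)|^2\le2\lambda^{-1}\|f\|_2\|\lambda f'\|_2$ gives
$$|\nu-\nu_\infty|+|A-M_d(0)|\lesssim Q_0\tau^{1/8}\qquad(\lambda\ge\delta). \tag{3.7}$$

*Step 2: the remainder.* Write
$$\mathcal R=M_d-M_d(0)-i\chi g\nu+\mathcal K(g\nu),\qquad \mathcal KF:=i\,\mathcal CF-\frac1{2\pi}\int_\lambda^\infty F\,\frac{d\mu}\mu .$$
In logarithmic variables, $\mathcal K-\frac i2$ is a convolution with kernel $\frac1{2\pi}\,\mathrm{p.v.}\big((1-e^{-s})^{-1}-\mathbf 1_{s>0}\big)$, where $s=\ln(\mu/\lambda)$. This is a multiple of a truncated Hilbert kernel plus an integrable function. So $\mathcal K$ is bounded on $L^2(d\lambda/\lambda)$.

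Apply this bound to the part of $g\nu$ supported in $\mu<\delta^{1/2}$. For $\mu>\delta^{1/2}$ and $\lambda<\delta$, the kernel of $\mathcal K$ is $O(\lambda/\mu^2)$. We obtain
$$\int_0^\delta|\mathcal R|^2\frac{d\lambda}\lambda\lesssim\frac{Q_0^2}{\ln t},\qquad\text{hence}\qquad\int_0^\delta|V\mathcal R|\lesssim\frac{Q_0}{\ln t}. \tag{3.8}$$

By (3.8), every dyadic interval near $0$ contains a point where $|\mathcal R|\le1$. Since $Z$ and $\lambda A'$ are bounded, $A$ is bounded. Thus $Q:=Q_0+\sup|A|$ is finite. Moreover $N-M\to0$, $\Gamma\to1$ and $g\to0$ as $\lambda\downarrow0$, so $\nu-Z\to0$. By (3.8) again,
$$\liminf_{\lambda\downarrow0}|\nu-A|=0. \tag{3.9}$$

*Step 3: the coefficient.* We claim that on $(0,\delta)$,
$$V=\eta'-P+V_1,\qquad |\eta|\lesssim\epsilon_0,\qquad 0\le P\le\epsilon_0/\lambda,\qquad \int_0^\delta|V_1|\lesssim\frac1{\ln t}. \tag{3.10}$$
Identity (2.2), with amplitude $a/\lambda$, gives
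$$2\pi V=2\pi\eta'+i\Big(\frac\omega\lambda\,a\Big)'e^{i\theta}+\frac{wa}\lambda(e^{i\theta}-1)+\frac{wa}\lambda,\qquad \eta:=-\frac{i\omega g}{2\pi\lambda}.$$
By Theorem 1.1, $\sup_{(0,\delta)}|a|+\int_0^\delta|a'|\lesssim1/\ln t$. We treat the last three terms in turn.

- The function $\omega/\lambda$ is bounded by one. On each of at most three intervals it is rational, of degree bounded in terms of $m$. So its total variation is $O(1)$, and the second term has $L^1(0,\delta)$ norm $O(1/\ln t)$.
- For $y\le\frac12$ we have $|\theta|\lesssim y/\gamma^2$. Hence (2.3) gives $\int w|e^{i\theta}-1|\,d\lambda/\lambda\lesssim1$, and the third term satisfies the same bound.
- In the nongeneric case, $|a|\lesssim\lambda^{1/2}$, and we take $P=0$. In the generic case, $\Gamma=1+O(\epsilon_0)$ and $a=-2\pi\epsilon_0+O(\epsilon_0^2)$, and we take $P=w\epsilon_0/\lambda$.

This proves (3.10).

*Step 4: integration.* Set $\nu_1:=\nu+\bar\eta A$ and $A_1:=A+\eta\nu$. By (3.6),
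$$\nu_1'=(P-\overline{V_1})A-\bar V\mathcal R-\bar\eta V\nu,\qquad A_1'=(P-V_1)\nu-\eta\bar V(A+\mathcal R).$$
Since $|\eta|(P+|V|)\lesssim\epsilon_0^2/\lambda$, the bounds (3.8) and (3.10) give
$$(\nu_1\pm A_1)'=\pm P(\nu_1\pm A_1)+f_\pm,\qquad \int_0^\delta|f_\pm|\lesssim\frac Q{\ln t}.$$
The function $P$ need not be integrable, but it is nonnegative. We integrate the minus equation forward from $0$, using (3.9), and the plus equation backward from $\delta$. Both integrating factors are at most one. Hence, on $(0,\delta]$,
$$|\nu_1-A_1|\lesssim\frac Q{\ln t},\qquad |\nu_1+A_1|\lesssim|\nu(\delta)|+|A(\delta)|+\frac Q{\ln t}.$$
The first bound at $\lambda=\delta$, together with (3.7), gives $|\nu_\infty-M_d(0)|\lesssim Q/\ln t$. Both bounds and (3.7) then give $Q\lesssim1+Q/\ln t$. Since $Q$ is finite, $Q\lesssim1$ for large $t$. ∎

### 3.4. Completing the proof

We first remove $\Gamma$. By (2.2),
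$$\Big|\int b(\Gamma-1)e^{i\theta}\Big|\lesssim\int\mathfrak r\,|\Gamma-1|+\int\frac{\Delta w\epsilon^2}\lambda .$$
The last term is $O(\epsilon_*\rho/\ln t)$ by Lemma 2.1 and (2.1). We have $\Gamma=1$ for $\lambda\le\lambda_*$. For $\lambda_*<\lambda\le\lambda_*+\delta$ we have $|\Gamma-1|\lesssim1/\ln t$, as one sees by separating the cases $\lambda_*\le\delta^{1/2}$ and $\lambda_*>\delta^{1/2}$. For larger $\lambda$, we have $(\Delta w)^{1/2}\lesssim\rho\delta^{-1/2}\le\rho^{1/2}\tau^{3/8}$. Lemma 2.1 now shows that the first term is also $O(\epsilon_*\rho/\ln t)$.

Combining this with (3.5) and Lemma 3.3 yields
$$\int b_tN=\int be^{i\theta}+O\Big(\epsilon_*\rho\Big(\frac1{\ln t}+\sum_j|\Phi_j|\Big)\Big),\qquad \int\frac{b_tN}{\lambda-\lambda_j}=O(\epsilon_*\rho).$$
Then (3.2) gives first $|\Phi_j|\lesssim|S_j|$, and next
$$|\Phi_j-S_j|\lesssim|S_j|\Big(\epsilon_*\rho+\sum_{k\ne j}|S_k|\Big).$$
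The speeds are distinct, so $|S_jS_k|\lesssim(t+|x|)^{-1}$. This is $O(\epsilon_*\rho/\ln t)$, because $\epsilon_*\rho\gtrsim(t+|x|)^{-1/2}$. Substituting in (3.1) and taking twice the real part proves (1.2). ∎

## 4. Proofs of Theorems 1.4 and 1.5

### 4.1. The decay law

In the nongeneric case, $\epsilon_*\rho\le t^{-1/2}\Lambda^{(3-m)/2}\le t^{-3/(2m)}$. The claim follows from Theorem 1.3.

In the generic case, $\epsilon_*\lesssim(1+\ln(\Lambda/\tau))/\ln t$, so $\epsilon_*\rho\lesssim\tau/\ln t$. Also $\rho\langle x-c_jt\rangle^{-1}\lesssim t^{-1/2}$, since either $\Lambda\gtrsim1$ or $|x-c_jt|\gtrsim t$. Thus the right side of (1.2) is $O(\tau/\ln^2t)$.

It remains to compare $u_{\rm lin}$ with $K$. Let $\tilde a:=b-2\pi/\ln\tau=b+2\pi m/\ln t$. Then
$$|\tilde a|+\Delta|\tilde a'|\lesssim\frac{1+\ln^2(\lambda/\tau)}{\ln^2t}+\Delta\beta .$$
For $\lambda\le\tau^{1/2}$ this follows from Theorem 1.1. For larger $\lambda$, the first term on the right is bounded below.

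Next, $1+\ln^2(\lambda/\tau)\lesssim(1+\ln^2(\Lambda/\tau))(y^{-1/2}+y)$, and (2.4) gives $\int w(y^{-1/2}+y)\lesssim\rho$. By (2.2),
$$\Big|\int\tilde ae^{i\theta}\Big|\lesssim\frac{\rho\,(1+\ln^2(\Lambda/\tau))}{\ln^2t}+(\rho^3\ell)^{1/2}\lesssim\frac\tau{\ln^2t},$$
where we used $\rho=\tau(\Lambda/\tau)^{1-m/2}$. This proves Theorem 1.4. ∎

### 4.2. Soliton resolution

Let $U:=u_{\rm sol}+u_{\rm lin}$, and fix $R>0$. Where $\Lambda>\tau$, we have $\rho^2|dx|=m(m-1)|d\Lambda|$. Hence $\int_{|x|\le Rt}\rho^2dx$ is bounded in $t$, and (1.2) gives
$$\|u-U\|_{L^2(|x|\le Rt)}\to0 .$$

By conservation of $E_0$ and the identities (A.1) and (A.2) below,
$$\|u(t)\|_{L^2}^2=4\pi\sum_j|\lambda_j|+\frac1\pi\|b\|_2^2 .$$
This is also the limit of $\|U(t)\|_{L^2}^2$. Indeed, the solitons separate, and $u_{\rm lin}(t,\cdot+c_jt)$ tends weakly to zero.

Approximating $b$ in $L^2$ by elements of $C_c^\infty(0,\infty)$ shows that $\limsup_t\|U\|_{L^2(|x|>Rt)}\to0$ as $R\to\infty$. Comparing total norms, we see that the same holds for $u$. Thus $u-U\to0$ in $L^2$. Both $u$ and $U$ are bounded in every $H^k$, so interpolation proves Theorem 1.5. ∎

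## Appendix A. Proofs of Theorems 1.1 and 1.2

Let $u\in\mathcal X$, $q:=\Pi u$ and $L:=L_u$. We use the following known facts ([16]; see also [8, Sections 2 and 4] and [10]). The operator $L$ is self-adjoint on $H^1_+$, with essential spectrum $[0,\infty)$. It has finitely many negative eigenvalues, all simple. Every normalized eigenfunction $\phi$, with eigenvalue $\lambda$, satisfies
$$|\langle q,\phi\rangle|^2=-2\pi\lambda. \tag{A.1}$$
If $\lambda<0$, then $\phi\in\operatorname{Dom}X^*$ and $\lambda I_+(\phi)=-\langle\phi,q\rangle$. On $\operatorname{Dom}X^*$,
$$X^*f=xf+\frac{I_+(f)}{2\pi i},\qquad [X^*,T_u]f=\frac i{2\pi}I_+(f)\,q .$$

Zero is not an eigenvalue. Suppose $L\psi=0$. Then $F:=\widehat{u\psi}\in H^1(\mathbb R)$, and $\xi\hat\psi=F$ for $\xi>0$. Hence $F(0)=0$ and $F(\xi)=o(|\xi|^{1/2})$. For $s>0$,
$$0=\langle L(e^{isx}\psi),\psi\rangle=s\langle e^{isx}\psi,\psi\rangle-\frac1{2\pi}\int_0^sF(\xi-s)\overline{F(\xi)}\,\frac{d\xi}\xi .$$
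The integral is $o(s)$, so $\psi=0$.

### A.1. Jost functions

This subsection recalls the constructions of [17, 2]; see also [6]. Let $Y$ be the space of continuous functions with finite norm $\sup\langle x\rangle^{-1/8}|f|$. Define
$$G_k(x):=\frac1{2\pi}\int_0^\infty\frac{e^{ix\xi}}{\xi-k}\,d\xi,\qquad \mathcal T_kf:=G_k*(uf).$$
For $k=\lambda>0$ we take the boundary value from above. Then
$$G_\lambda=ie^{i\lambda x}\mathbf 1_{x>0}+\tilde G_\lambda,\qquad \|\tilde G_\lambda\|_{L^2}=(2\pi\lambda)^{-1/2}.$$
The operator $\mathcal T_k$ maps $Y$ into $L^\infty$ and is compact on $Y$. It is norm continuous in $k$ up to $(0,\infty)$ from either side.

If $\psi=\mathcal T_\lambda\psi$, the imaginary part of $\int u|\psi|^2$ gives $\widehat{u\psi}(\lambda)=0$. Hardy's inequality then puts $\psi$ in $H^1_+$, so $\psi=0$ by (A.1). The same holds for the boundary value from below. We may therefore define
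$$N:=(1-\mathcal T_\lambda)^{-1}e^{i\lambda x},\qquad M:=(1-\mathcal T_\lambda)^{-1}1,\qquad \sigma:=\int uM\,dx .$$
For large $\lambda$, the operator $\mathcal T_\lambda$ on $L^\infty$ is a Volterra operator with kernel bounded by $|u|$, plus a term of norm $O(\lambda^{-1/2})$. So $N$, $M$, $b$ and $\sigma$ are uniformly bounded for $\lambda\ge1$.

If $\langle x\rangle f\in L^2$, the boundary value of $\langle(L-k)^{-1}\Pi f,\Pi f\rangle$ from below has imaginary part $-\frac12|\int f\bar N\,dx|^2$. By Stone's formula, the map $\Pi f\mapsto\int f\bar N\,dx$ extends to an operator $\mathcal F$ on $L^2_+$ satisfying
$$\mathcal FL=\lambda\mathcal F,\qquad \|f\|^2=\sum_j|\langle f,\phi_j\rangle|^2+\frac1{2\pi}\|\mathcal Ff\|_2^2. \tag{A.2}$$
In particular $b=\mathcal Fq$, and $\lambda^kb\in L^2$ for every $k$.

We have $\partial_\lambda(e^{-i\lambda x}G_\lambda)=-e^{-i\lambda x}/(2\pi\lambda)$. Therefore $e^{-i\lambda x}\mathcal T_\lambda e^{i\lambda x}$ is $C^1$ in $\lambda$ as an operator on $Y$, with a rank-one derivative. Differentiating the equation for $e^{-i\lambda x}N$ gives
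$$\partial_\lambda(e^{-i\lambda x}N)=-\frac{\bar b\,e^{-i\lambda x}}{2\pi\lambda}M. \tag{A.3}$$
Differentiate $\int_{|x|<R}u\bar N\,dx$ and let $R\to\infty$, using (A.2). The result is
$$b'=-i\mathcal F\Pi(xu)-\frac{\bar\sigma\,b}{2\pi\lambda}. \tag{A.4}$$
We take $\beta:=|\mathcal F\Pi(xu)|$.

### A.2. Zero energy

Let $\zeta:=2\pi/(\ln\lambda-i\pi)$, and let $\gamma_E$ be Euler's constant. The expansion of the exponential integral gives
$$G_\lambda(x)=G^0(x)-\zeta^{-1}+O(|\lambda x|^{1/8}),\qquad G^0(x):=-\frac1{2\pi}\Big(\ln|x|+\gamma_E-\frac{i\pi}2\operatorname{sgn}x\Big).$$
Put $\mathcal A\psi:=\psi-G^0*(u\psi)$. For $\psi=N$ or $\psi=M$, and $c:=\zeta^{-1}\int u\psi$, we obtain
$$(\mathcal A+O(\lambda^{1/8}))\psi+c=1+O(\lambda^{1/8}),\qquad \int u\psi=\zeta c, \tag{A.5}$$
with errors measured in the operator norm and in $Y$, respectively. The operator $\mathcal B(\psi,c):=(\mathcal A\psi+c,\int u\psi)$ on $Y\times\mathbb C$ is a compact perturbation of the identity.

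Suppose $\mathcal B(\psi,c)=0$. Then $\psi+c=\frac1{2\pi}\int_0^\infty e^{ix\xi}\,\widehat{u\psi}\,d\xi/\xi$ is bounded, so $\widehat{u\psi}\in H^1$. By Hardy's inequality, $\psi+c\in H^1_+$, and $L(\psi+c)=-cq$. If $c=0$, this forces $\psi=0$. Conversely, if $LW=q$, then $\xi\hat W=\widehat{u(1+W)}$ vanishes at $0^+$, and $\mathcal B(1+W,-1)=0$. Thus **$u$ is generic if and only if $\mathcal B$ is invertible.**

*Generic case.* Since $\mathcal B(0,1)=(1,0)$, (A.5) gives $(\psi,c)=(0,1)+O(|\zeta|)$. Hence $N,M\to0$ in $Y$, and both $\bar b$ and $\sigma$ equal $\zeta+O(|\zeta|^2)$.

*Nongeneric case.* Let $M_0:=1+W$, so that $\mathcal AM_0=1$ and $\int uM_0=0$. The operator $\mathcal A$ is symmetric for the form $\int uf\bar g$. So $\mathcal A\psi=0$ implies $\int u\psi=\int u\psi\,\overline{\mathcal AM_0}=0$, and then $\psi=0$. Thus $\mathcal A$ is invertible, and (A.5) gives
$$\psi=(1-c)M_0+O\big(\lambda^{1/8}(1+|c|)\big),\qquad \zeta c=O\big(\lambda^{1/8}(1+|c|)\big).$$
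Hence $c\to0$, both $N$ and $M$ tend to $M_0$ in $Y$, and $b,\sigma=O(\lambda^{1/8})$. Gronwall's inequality in (A.4) improves this to $|b|\lesssim\int_0^\lambda\beta\lesssim\lambda^{1/2}$.

In both cases $|\sigma|\lesssim\epsilon_0$, so (A.4) completes the proof of Theorem 1.1. We have also shown that $N$ and $M$ are bounded in $Y$ on $(0,\infty)$, and that $N-M\to0$ in $Y$ as $\lambda\downarrow0$.

For Theorem 1.2, openness follows from the continuity of $\mathcal B$ in $u$. Next, let $\mathcal A_\mu$ be the operator $\mathcal A$ for the potential $\mu u$. For $\mu\ne0$, this potential is generic exactly when $(\psi,c)\mapsto(\mathcal A_\mu\psi+c,\int u\psi)$ is invertible. For small $\mu$, this means that
$$\int u\,\mathcal A_\mu^{-1}1=\int u+\mu\int u\,(G^0*u)+O(\mu^2)$$
is nonzero. If $\int u=0$, the coefficient of $\mu$ is $\frac1{2\pi}\int_0^\infty|\hat u|^2d\xi/\xi>0$. So all small $\mu\ne0$ give generic data, and the analytic Fredholm theorem finishes the proof. ∎

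## Appendix B. Proof of Proposition 3.1

### B.1. A fixed potential

For $f\in H^1_+$ we have $\mathcal Ff\in L^1$. So (A.2) and the bound on $N$ give, at every $x$,
$$f(x)=\sum_j\langle f,\phi_j\rangle\phi_j(x)+\frac1{2\pi}\int\mathcal Ff(\lambda)\,N(x,\lambda)\,d\lambda .$$
Put $\Phi_j:=\langle q,\phi_j\rangle\phi_j$. Taking $f=q$ gives (3.1) at $t=0$. Taking $f=(L-k)^{-1}q=(1-\mathcal T_k)^{-1}1-1$ and letting $k\to\lambda+i0$ gives the second equation of (3.3). The first is (A.3).

By (A.1), $I_+(\Phi_j)=2\pi$. Applying $X^*$ to the eigenvalue equation gives
$$(L-\lambda_j)X^*\Phi_j=i(q-\Phi_j),\qquad X^*\Phi_j=x\Phi_j-i .$$
The component of $X^*\Phi_j$ along $\phi_j$ is $-p_j\Phi_j$. So the expansion of $f=X^*\Phi_j$ is (3.2).

Finally, $\|\Phi_j\|_{L^2}^2=2\pi|\lambda_j|$, and $\|D\Phi_j\|_{L^2}\le|\lambda_j|\|\Phi_j\|_{L^2}+\|u\|_{L^2}\|\Phi_j\|_{L^\infty}$. These bound $\|\Phi_j\|_{L^\infty}$ in terms of $\lambda_j$ and $\|u\|_{L^2}$.

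It remains to show that the solution exists and stays in $\mathcal X$, that $\lambda_j$ is constant, and that $b$ and $p_j$ evolve to $b_t$ and $p_j-c_jt$.

### B.2. Existence of the flow

We use the commuting flows of Killip, Laurens and Vişan [13]. For large $\kappa$, let $W_\kappa:=(L+\kappa)^{-1}q$ and $\mathcal H_\kappa:=\langle W_\kappa,q\rangle$. Then $\nabla\mathcal H_\kappa=2\operatorname{Re}W_\kappa+|W_\kappa|^2$. The vector field $\partial_x\nabla\mathcal H_\kappa$ is locally Lipschitz on each $H^k$, $k\ge1$. It conserves all the $E_j$, which control the Sobolev norms.

Expanding the resolvent gives, in each $H^k$ and uniformly on bounded subsets of $H^\infty$,
$$\nabla\mathcal H_\kappa=\sum_{j<m}(-1)^j\kappa^{-j-1}\nabla E_j+O(\kappa^{-m-1}),\qquad \nabla E_j=2\operatorname{Re}L^jq-\sum_{k+l=j-1}L^kq\,\overline{L^lq}.$$
A Vandermonde system therefore gives constants $\alpha_l$ such that $\kappa^m\sum_{l=1}^m\alpha_l\mathcal H_{l\kappa}$ has gradient $\nabla E_{m-1}+O(1/\kappa)$. The corresponding solutions are global. They and their time derivatives are bounded in every $H^k$, uniformly in $t$ and $\kappa$.

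By Rellich's theorem, $\nabla E_{m-1}$ is weakly sequentially continuous from $H^{m+1}$ to $L^2$. Ascoli's theorem then yields a solution of (1.1) that is Lipschitz in time in every $H^k$. It is unique, because every solution in $C(\mathbb R,H^s)$ with $s>m-\frac12$ is given by the explicit formula of [10, Theorem 1].

### B.3. Evolution of the scattering data

By [10, Sections 2 and 3], $\partial_tL=[B,L]$, where
$$B:=i\Big(T_{L^{m-1}q}+T_{\overline{L^{m-1}q}}-\sum_{k+l=m-2}T_{L^kq}T_{\overline{L^lq}}\Big)$$
is bounded and skew-adjoint, and
$$2\pi[X^*,B]f=\sum_{k+l=m-2}\langle f,L^lq\rangle L^kq-I_+(f)L^{m-1}q. \tag{B.1}$$
Let $\mathcal U'=B\,\mathcal U$ with $\mathcal U(0)=1$. Then $L_{u(t)}=\mathcal U L_{u_0}\mathcal U^*$, so the $\lambda_j$ are constant. Applying the Lax equation to $(1-isx)^{-1}$ and letting $s\downarrow0$ gives $\partial_tq=\mathcal Pq$, where $\mathcal P:=B+iL^m$. Hence
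$$q(t)=\mathcal U(t)e^{itL_{u_0}^m}q(0).$$

*Persistence of decay.* The nonlinear terms in $\nabla E_{m-1}$ have bounded Fourier transforms on $(0,1)$. So $\hat q(t,\xi)=e^{it\xi^m}\hat u_0(\xi)+O(\xi)$ there, locally uniformly in $t$.

For $0<s<1$, let $\Sigma_sf:=\Pi(e^{-isx}f)$. Then $[\Sigma_s,D]=s\Sigma_s$ and $[\Sigma_s,T_a]f=\Pi\big(a(1-\Pi)(e^{-isx}f)\big)$. Consequently,
$$\|[\Sigma_s,T_a]f\|_{H^k}\lesssim_k s\,\|a\|_{H^k}\|\hat f\|_{L^\infty(0,1)} .$$
The operator $\mathcal P$ is a polynomial in $D$ and Toeplitz operators with $H^\infty$ symbols. These preserve the class of $f\in H^\infty_+$ with $\hat f\in L^\infty(0,1)$. Hence $\|[\Sigma_s,\mathcal P]q\|_{L^2}=O(s)$, locally uniformly in $t$.

Since $\mathcal P$ is skew-adjoint, we get $\|(\Sigma_s-1)q(t)\|_{L^2}=O(s)$, which means $\hat q(t)\in H^1(0,\infty)$. The value $\hat q(t,0^+)=\hat u_0(0)$ is real, so $\hat u(t)\in H^1(\mathbb R)$. Thus $u(t)\in\mathcal X$.

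*Soliton parameters.* By (B.1), $\mathcal U(t)$ preserves $\operatorname{Dom}X^*$. For $\phi=\mathcal U(t)\phi_j$, (A.1) and (B.1) give
$$\frac d{dt}\langle X^*\phi,\phi\rangle=\langle[X^*,B]\phi,\phi\rangle=-(m-1)\lambda_j^{m-1}-\lambda_j^{m-1}=c_j .$$
So $p_j(t)=p_j-c_jt$.

*Reflection coefficient.* Let $\hat f\in C_c^\infty(0,\infty)$ and $f_s:=f(\cdot-s)$. The normalization of $N$ gives $e^{is\lambda}\mathcal Ff_s\to\hat f$ pointwise as $s\to-\infty$. The convergence also holds in $L^2$, because the norms are at most $\|\hat f\|_2$. Hence, for every potential in $\mathcal X$ and every $\varphi\in L^2_+$,
$$\lim_{s\to-\infty}\langle e^{-isL}\varphi,f_s\rangle=\frac1{2\pi}\int\mathcal F\varphi\;\overline{\hat f}.$$
The symbols in $B$ vanish at infinity, so $\|\mathcal U(t)^*f_s-f_s\|_{L^2}\to0$. Apply the last formula to both sides of
$$\langle e^{-isL_{u(t)}}q(t),f_s\rangle=\langle e^{-isL_{u_0}}e^{itL_{u_0}^m}q(0),\,\mathcal U(t)^*f_s\rangle .$$
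This shows that the reflection coefficient of $u(t)$ is $e^{it\lambda^m}b$. Applying Section B.1 to $u(t)$ completes the proof. ∎
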